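# Homological mirror symmetry for Newton nondegenerate singularities and the Berglund–Hübsch conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a convenient Newton nondegenerate hypersurface singularity in any number of variables. We identify its Fukaya–Seidel category, and the wrapped Fukaya category of its Milnor fibre, with categories of graded matrix factorizations on an explicit toric stack and on its boundary. We deduce the homological Berglund–Hübsch conjecture and the Lekili–Ueda conjecture, with their $\mathbb Z$-gradings, for all invertible polynomials.

## 1. Introduction

### 1.1 The problem and previous results

An *invertible polynomial* is a sum, in disjoint sets of variables, of chains $x_1^{n_1}x_2+\dots+x_r^{n_r}$ and loops $x_1^{n_1}x_2+\dots+x_r^{n_r}x_1$, with all $n_i\ge2$. If $W=\sum_i\prod_jx_j^{a_{ij}}$, its transpose is $W^T=\sum_j\prod_iz_i^{a_{ij}}$. Let $\Gamma$ be the group of diagonal matrices that multiply all monomials of $W^T$ by the same scalar. There are two conjectures:

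$$\mathcal F(W)\simeq \operatorname{mf}([\mathbb A^n/\Gamma],W^T),\tag{BH}$$

$$\mathcal W(W^{-1}(1))\simeq \operatorname{mf}([\mathbb A^{n+1}/\Gamma],\,W^T+z_0z_1\cdots z_n).\tag{LU}$$

The first is the homological Berglund–Hübsch conjecture [Tak]. The second is due to Lekili and Ueda [LU1].

Conjecture (BH) was known for Brieskorn–Pham polynomials and sums of types $A$ and $D$ [FU], and for $n=2$ [HS]. For chains, Varolgunes [Va] and Aramaki–Takahashi [AT] proved it on Grothendieck groups. Polishchuk and Varolgunes [PV] then reduced the chain case to a recursion, which they proved on the B-side and sketched on the A-side. An unpublished approach of Gammage and Smith is mentioned in [Ga].

Conjecture (LU) was known for $n=2$ [Ha], for simple singularities [LU2], and for Brieskorn–Pham polynomials [LU3]. Gammage [Ga] obtained a $\mathbb Z/2$-graded version, conditional in general on a further conjecture. Among non-invertible singularities, Keating [Ke] treated the family $T_{p,q,r}$.

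### 1.2 Results

The coefficient field is $\mathbf k=\mathbb C$. Fukaya and factorization categories are $\mathbb Z$-graded, pretriangulated and idempotent complete. We write $\operatorname{mf}$ for the absolute derived category of coherent factorizations [EP, BFK].

Let $f:(\mathbb C^n,0)\to(\mathbb C,0)$ have an isolated critical point. A page of its Milnor open book, with a collar removed, is a Liouville hypersurface $F_f\subset S^{2n-1}$ (see [CNP]). It is the standard Liouville model of the Milnor fibre, and is Weinstein up to deformation. The *Fukaya–Seidel category* is the partially wrapped category
$$\mathcal F(f)=\mathcal W(\mathbb C^n,F_f).$$
This is the Ganatra–Pardon–Shende definition, which is the one proposed for (BH) in [Va] and used in [LU1]. We do not use or reprove its comparison with Seidel's directed category.

Assume that $f$ is *convenient*: its Newton polyhedron meets every coordinate axis. Assume also that it is *nondegenerate*: for each compact face $\Delta$, the truncation $f_\Delta$ has no critical point in $(\mathbb C^*)^n$. Nondegeneracy is a Zariski open condition, and it holds for generic coefficients [Ko].

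Choose a regular lattice triangulation of the union of the compact faces, with vertices $a_1,\dots,a_N\in\mathbb Z^n_{\ge0}$. The cones over its simplices form a fan $\Sigma$ with support $\mathbb R_{\ge0}^n$. We identify cones with subsets of $\{1,\dots,N\}$. Put
$$y_j=\prod_iz_i^{a_{ij}},\qquad w=y_1+\dots+y_n,\qquad \Gamma=\{\lambda\in\mathbb G_m^N:y_1(\lambda)=\dots=y_n(\lambda)\},$$
$$U=\{z\in\mathbb A^N:\{i:z_i=0\}\in\Sigma\},\qquad \mathcal Y=[U/\Gamma],\qquad\partial\mathcal Y=\{z_1\cdots z_N=0\}.$$

**Theorem A.** $\mathcal F(f)\simeq\operatorname{mf}(\mathcal Y,w)$.

**Theorem B.** $\mathcal W(F_f)\simeq\operatorname{mf}(\partial\mathcal Y,w)$.

**Corollary C.** *(BH) and (LU) hold for every invertible polynomial.*

For example, $f=x_1^p+x_2^q+x_3^r+x_1x_2x_3$ with $\frac1p+\frac1q+\frac1r<1$ gives $w=z_4(z_1^p+z_2^q+z_3^r)$. Theorem A then recovers Keating's mirror, the orbifold line $\mathbb P^1_{p,q,r}$.

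### 1.3 Method and credit

We first compute a skeleton of $F_f$ inside the sphere. Its shape comes from [FLTZ, RSTZ], and the idea of cutting off small monomials is that used in [GS], following Mikhalkin and Abouzaid. As in Nadler's work [Na], we then pass to conic sheaves.

The mirror functor is built from the one-variable case. After adjoining all roots of the variables, every factorization on $\mathcal Y$ is approximated by products of one-variable factorizations. This step uses the polytope sheaves of [FLTZ] and the "almost mathematics" viewpoint of Vaintrob and of [KZ]. The form of the mirror is the one predicted by Hori–Vafa and Clarke duality.

### 1.4 Quoted results and conventions

We use three results from Floer theory.

* **(F1)** [GPS1, §1]. The category $\mathcal W(X,F)$ is invariant under deformations of the Liouville hypersurface $F$, and is unchanged if $F$ is replaced by its core. Removing a mostly Legendrian component of a stop is the quotient by its linking disks. If that component is the core of a Weinstein $F$, these disks generate the same subcategory as the image of $\mathcal W(F)$.
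* **(F2)** [GPS1, Example 10.7]. If $F'$ is a small Reeb pushoff of $F$, then $\mathcal W(F)\to\mathcal W(X,F\sqcup F')$ is fully faithful.
* **(F3)** [GPS2, Theorem 1.4]. Let $\mathbb L\subset\mathbb C^n$ be a closed subanalytic isotropic cone. Then $\mathcal W(\mathbb C^n,\partial_\infty\mathbb L)^{op}$ is the category of compact objects of $\mu sh_{\mathbb L}(\mathbb L)$, and linking disks corepresent microstalks.

As in [GPS2], we use the results of [KS] for unbounded complexes. Functors on constructible sheaves and Hom spaces are derived. Grothendieck duality and a sign change identify each $\operatorname{mf}$ with its opposite [EP], so we omit "op".

We regard the $a_i$ as linear forms on $\mathbb R^n$ and write $A=(a_i):\mathbb R^n\to\mathbb R^N$. The symbol $\mathbf 1$ denotes $(1,\dots,1)$.

A vector $d\in\mathbb R^N$ is *ample* if, for each maximal $\sigma\in\Sigma$, the solution $v_\sigma$ of $a_i(v)=d_i$ $(i\in\sigma)$ satisfies $a_k(v_\sigma)<d_k$ for $k\notin\sigma$. In that case the sets of equalities holding at points of $\{Av\le d\}$ are exactly the cones of $\Sigma$. Regularity of the triangulation means that ample vectors exist.

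A cone $\tau$ is *interior* if it meets $\mathbb R^n_{>0}$. Its open star $\operatorname{St}(\tau)$ is then an open subset of $\mathbb R^n_{>0}$.

## 2. The skeleton

Each $p\in\mathbb R^n_{\ge0}$ is uniquely $\sum r_i(p)a_i$ with $r_i\ge0$ and $\{i:r_i>0\}\in\Sigma$. The functions $r_i$ are Lipschitz. For $x\in\mathbb C^n$ let $p=(|x_j|^2)_j$ and $\theta_j=\arg x_j/2\pi$. Note that $r_i(p)>0$ implies $x^{a_i}\ne0$.

For a nonempty finite set $\Xi\subset(\mathbb Q/\mathbb Z)^N$ define
$$\mathbb L_\Xi=\{x:\text{ for some }c\in\Xi,\ \arg x^{a_i}=2\pi c_i\text{ whenever }r_i(p)>0\}.$$
This is a closed semialgebraic cone. It is isotropic because $\sum p_j\,d\arg x_j=\sum r_i\,d\arg x^{a_i}$. We write $\mathbb L_m$ when $\Xi=(\frac1m\mathbb Z/\mathbb Z)^N$. We also write $\mathbb L_+=\mathbb L_1$ and $\mathbb L_-=\mathbb L_{\{\mathbf 1/2\}}$.

**Theorem 2.1.** *The pages $\{f>0\}$ and $\{f<0\}$ can be deformed, through pairs of disjoint Liouville hypersurfaces, to hypersurfaces with cores $\mathbb L_\pm\cap S^{2n-1}$.*

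### 2.1 Admissible pairs

A *toric sphere* is a level set $M=\{\varphi=1\}$, where $\varphi$ is smooth, proper, $T^n$-invariant and strictly plurisubharmonic on $\mathbb C^n$, with $\varphi(0)=0$. Put $p_j=\partial\varphi/\partial\log|x_j|\ge0$ and $\alpha=\sum p_j\,d\arg x_j$. We define $\mathbb L_\pm\cap M$ using this $p$.

Convex combinations of the functions $\varphi$ connect any two toric spheres. The resulting Gray isotopy commutes with $T^n$ and with complex conjugation. It therefore preserves the ray of $p$ and all arguments, and hence preserves $\mathbb L_\pm$.

Let $V$ be the Liouville field and $R$ the Reeb field. Define $X_h$ by $\iota_{X_h}d\alpha=-dh$. Define $Z_h$ by the same equation within the contact distribution of $M$. Then
$$Z_h=X_h-(Vh)R+(Rh)V.\tag{1}$$

For a smooth function $g=g_1+ig_2:M\to\mathbb C$, call $(M,g)$ *admissible* if, for some $\nu>0$,
$$\operatorname{Im}(\bar g\,Rg)+\nu\,Z_{g_1}g_2>0\quad\text{on }M.\tag{2}$$

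Where $g\neq0$, condition (2) says that $\arg g$ increases along the Reeb field of $\alpha/|g|^\nu$. So this form restricts to a Liouville form on the page $\{g>0\}$. Its Liouville field is a positive multiple of $Z_{g_2}$. Near $g=0$, condition (2) gives $Z_{g_2}g_1<0$. Hence $\{g\ge\delta\}$ is a Liouville hypersurface for small $\delta$. Its core consists of the points whose forward $Z_{g_2}$-orbit stays in $\{g>0\}$.

The same holds for $-g$. The set of valid $\nu$ is convex, so a path of admissible pairs deforms both pages.

**Lemma 2.2.** *Let $f_s$ be a piecewise linear path of nondegenerate germs with the same convenient Newton polyhedron. Then $(M,f_s)$ is admissible for all $s$ and all toric spheres $M$ in some neighbourhood of $0$.*

*Proof.* For holomorphic $g$ we have $Z_{g_1}g_2\ge0$. At a point of equality, $x_j\partial_jg=\lambda p_j$ for some $\lambda\in\mathbb C$, and $\operatorname{Im}(\bar gRg)=\operatorname{Re}(\bar\lambda g)$. It suffices to show that this is positive, since we may then take $\nu$ large.

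Suppose it fails arbitrarily near $0$. Curve selection gives an analytic arc $(x(t),s(t),\lambda(t))$ with $0\ne x(t)\to0$ and
$$|\lambda|=1,\qquad\bar\lambda x_j\partial_jf_s\ge0,\qquad\operatorname{Re}(\bar\lambda f_s)\le0.$$
Let $m_j$ be the orders of the nonzero $x_j(t)$. Let $e$ be the least order of a monomial in the Newton polyhedron. All $x_j\partial_jf_s$, and also $\partial_sf_s$, have order at least $e$. By nondegeneracy, some $x_j\partial_jf_s$ has order exactly $e$. Thus
$$t\tfrac d{dt}f_s(x)=\sum m_jx_j\partial_jf_s+O(t^{e+1})=C\lambda(0)t^e+O(t^{e+1}),\qquad C>0.$$
Integrating gives $\operatorname{Re}(\bar\lambda f_s)>0$ for small $t$, a contradiction. ∎

Nondegeneracy is Zariski open. So we may replace $f$ by any nondegenerate germ with the same Newton polyhedron, and use any small toric sphere.

### 2.2 A tropical model

Fix a small $\eta>0$ and let $\epsilon=\eta^2$. Constants below depend only on the $a_i$.

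Choose $D$ such that every vector within sup-distance $|\log\epsilon|$ of $D$ is ample. The $a_i$ lie on the boundary of a convex polyhedron, so $-\mathbf 1$ satisfies the weak ampleness inequalities. Hence $D-K\mathbf 1$ has the same property as $D$ for all $K\ge0$. Put $u_i=e^{K-D_i}x^{a_i}$. Taking logarithms gives
$$\{i:|u_i|>\epsilon\}\in\Sigma\quad\text{on}\quad\Omega=\{\text{all }|u_i|\le2\}.\tag{3}$$

The polynomial $\sum u_i$ is nondegenerate. Indeed, suppose $\sum_{a_i\in\Delta}u_ia_i=0$ at a point of the torus. Move the point towards $0$ using a positive normal of $\Delta$, and increase $K$, so that $\max_i|u_i|=\max_{\Delta}|u_i|=1$. Then (3) contradicts the linear independence of the vertices of a simplex.

So take $f=\sum u_i$, with $K$ so large that $\Omega$ lies in the unit ball and in the neighbourhood of Lemma 2.2. (Changing $K$ only rescales $f$.) Take
$$\varphi=\sum_i\Big(\sqrt{|u_i|^2+\epsilon^2}-\epsilon\Big)+\epsilon|x|^2 .$$
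Then $M\subset\Omega$. On $M$ we have $\sum|u_i|=1+O(\epsilon)$ and $p=\sum|u_i|a_i+O(\epsilon)$. By (3),
$$r_i(p)=|u_i|+O(\epsilon).\tag{4}$$

Let $\phi_i=\arg u_i$, and let $H$ be the Hessian of $\varphi$ in the variables $\log|x_j|$. Put
$$G_{ik}=a_i^TH^{-1}a_k,\qquad\gamma_i=a_i^TH^{-1}p,\qquad\gamma=p^TH^{-1}p.$$
Then $X_{\log|u_i|}\phi_k=G_{ik}$, $V\log|u_i|=\gamma_i$ and $R\phi_i=\gamma_i/\gamma$. We claim that
$$|u_i||u_k|G_{ik}=\delta_{ik}|u_i|+O(\eta),\qquad|u_i|\gamma_i=|u_i|+O(\eta),\qquad\gamma=1+O(\eta).\tag{5}$$

By continuity it suffices to prove this on the torus. There $H=\sum h_ia_ia_i^T+\operatorname{diag}(4\epsilon|x_j|^2)$, where
$$h_i=|u_i|+O(\epsilon),\qquad h_i\ge|u_i|^2/(|u_i|+\epsilon).$$
Since $G_{ii}\le1/h_i$, Cauchy–Schwarz gives the first estimate unless both indices lie in $\sigma=\{i:|u_i|>\epsilon\}$.

The vectors $a_i$, $i\in\sigma$, are independent. The remaining part of $H$ is nonnegative and $O(\epsilon)$. The formula $a^TH^{-1}a=\max_v(2a(v)-v^THv)$ therefore gives
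$$\operatorname{diag}(h_i+C\epsilon)^{-1}\le(G_{ik})_{i,k\in\sigma}\le\operatorname{diag}(h_i)^{-1}.$$
This proves the first estimate.

For the other two, note that
$$p=\sum_i\frac{|u_i|^2}{\sqrt{|u_i|^2+\epsilon^2}}\,a_i+(2\epsilon|x_j|^2)_j .$$
The coefficient of $a_i$ differs from $|u_i|$ by at most $\epsilon|u_i|/(|u_i|+\epsilon)$. So $p-\sum|u_i|a_i$ has $H^{-1}$-norm $O(\eta)$, and (5) follows.

### 2.3 Proof of Theorem 2.1

Let $\chi$ be smooth and convex, with $\chi(r)=0$ for $r\le\eta$ and $\chi(r)=r-2\eta$ for $r\ge3\eta$. Write $\chi_i=\chi(|u_i|)$ and $\chi_i'=\chi'(|u_i|)$, and put
$$g=\sum_k\chi_ke^{i\phi_k}.$$
By (5) we have $Vg=g+O(\eta)$, $Rg=ig+O(\eta)$, and
$$X_{g_1}g_2=\sum_{i,k}\chi_i'|u_i|\chi_kG_{ik}\cos(\phi_i-\phi_k)=1+O(\eta).$$
Then (1) gives
$$Z_{g_1}g_2=1-|g|^2+O(\eta),\qquad\operatorname{Im}(\bar gRg)=|g|^2+O(\eta).\tag{6}$$
So $(M,g)$ is admissible with $\nu=1$. The same estimates hold along the segment from $f$ to $g$. It remains to find the core of $\{g>0\}$.

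A dot denotes the derivative along $Z_{g_2}$. By (1),
$$\dot p=(Rg_2)p-\sum\chi_i\cos\phi_i\,a_i .$$
By (4), $\chi_i\le(r_i-\eta/2)_+$. So $\dot p$ is tangent to the smallest cone containing $p$, and
$$\dot r_i=(Rg_2)r_i-\chi_i\cos\phi_i .\tag{7}$$
In particular $|\dot r_i|\le Cr_i$, so $\tau=\{i:r_i>0\}$ is constant along each orbit.

For $i\notin\tau$ we have $\chi_i=\chi'_i=0$. Using $g_2=0$, we get for $k\in\tau$
$$\dot\phi_k=\sum_{i\in\tau}\Big(\chi_i'|u_i|G_{ik}-\frac{\gamma_k}{\gamma}\big(\chi_i'|u_i|\gamma_i-\chi_i\big)\Big)\sin\phi_i.\tag{8}$$
Thus $\mathbb L_+\cap M$ is invariant in both time directions. It lies in $\{g>0\}$, so it lies in the core.

Conversely, take an orbit in the core. By (6), $\dot g=-1+g^2+O(\eta)$. Hence $g\ge1-C\eta$ at all times, since otherwise $g$ reaches $0$. After enlarging $C$, (7) gives
$$\dot r_i\ge(1-C\eta)r_i-(r_i-\eta/2)_+ .$$
The right side is positive for $0<r_i\le1/(4C)$. So eventually $r_i\ge1/(4C)$ for all $i\in\tau$, and this bound does not depend on $\eta$.

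From then on $\chi_i'=1$ for $i\in\tau$. Also $\cos\phi_i\ge\frac12$, because $g\geq 1-C\eta$. Equation (8) becomes
$$\dot\phi_k=\sin\phi_k+O(\eta)\max_{i\in\tau}|\sin\phi_i|.$$
So $\sum_{\tau}\sin^2\phi_i$ grows exponentially unless it vanishes. It is bounded, so it vanishes, and the orbit lies in $\mathbb L_+$. Replacing every $u_i$ by $-u_i$ treats the opposite page. ∎

## 3. Conic sheaves

Let $\mathcal T$ be Tamarkin's category [Tam]. It consists of the sheaves $F$ on $\mathbb R^n_q\times\mathbb R_t$ for which $F*\mathbf k_{[0,\infty)}\to F$ is an isomorphism, where $*$ is convolution in $t$. External products in $\mathcal T$ are also taken by convolution in $t$.

Write covectors as $\xi\,dq+\xi_0\,dt$. Objects of $\mathcal T$ satisfy $SS(F)\subset\{\xi_0\ge0\}$ and $\Gamma_c(F)=0$. They vanish if $SS(F)\subset\{\xi_0=0\}$.

Let $\mathcal C\subset\mathcal T$ consist of the sheaves that are constant along the orbits of $(q,t)\mapsto(\lambda q,\lambda^2t)$, $\lambda>0$. For these, $SS(F)\cap\{\xi_0=1\}$ lies in the hypersurface $t=-\frac12\langle q,\xi\rangle$. Identify this hypersurface with $\mathbb C^n$ by $x=\xi+iq$. The form $dt+\xi\,dq$ restricts to the radial Liouville form. We obtain a closed cone $ss(F)\subset\mathbb C^n$. Put
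$$\mathcal C_{\mathbb L}=\{F\in\mathcal C:ss(F)\subset\mathbb L\}.$$

The Fourier transform, with stalks
$$(\mathfrak FF)_{(q',t')}=\Gamma_c(\{t+\langle q,q'\rangle\le t'\},F),$$
is an autoequivalence of $\mathcal T$ [Tam, Theorem 3.5]. On $\{\xi_0=1\}$ it moves microsupport by $(q,\xi,t)\mapsto(\xi,-q,t+\langle q,\xi\rangle)$. This follows from [KS, 5.5.5] after homogenizing with one more variable.

Every element of $SL_2(\mathbb R)$ is a product of four alternately lower and upper unitriangular matrices. So we can compose $\mathfrak F^{\pm1}$ with shears $t\mapsto t+\sum s_jq_j^2$ to obtain, for each $b\in\mathbb R^n$, an autoequivalence $\mathsf R_b$ of $\mathcal C$. It rotates $ss$ by $(e^{2\pi ib_j})_j$ and commutes with external products.

**Lemma 3.1.**

1. *For $F\in\mathcal C$, the set $ss(F)$ is the closure of $ss(F)\cap(\mathbb C^*)^n$.*
2. *Suppose $ss(F)\cap\{q=0\}\subset\{0\}$. Then $F$ vanishes on some region $\{t<-C|q|^2\}$, and $SS(F)$ has no nonzero covector with $\xi_0=0$.*
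3. *For $\mathbb L=\mathbb L_\Xi$ we have $\mathcal C_{\mathbb L}\simeq\mu sh_{\mathbb L}(\mathbb L)$. Constructible objects of $\mathcal C_{\mathbb L}$ with perfect stalks are compact.*

*Proof.* (1) Suppose not. Choose a point of $ss(F)$ outside that closure with as few zero coordinates as possible. Near it, $ss(F)\subset\{q_j=\xi_j=0\}$ for some $j$. This contradicts involutivity [KS, 6.5.2, 6.5.4].

(2) On $ss(F)$ we have $|\xi|\le C|q|$. So over $\{t<-C|q|^2\}$ the sheaf is constant in $t$. Its stalks there are $\Gamma_c(\{q\}\times(-\infty,t],F)=0$. By involutivity, the nonzero covectors in $SS(F)\cap\{\xi_0=0\}$ form a set invariant under $t$-translation. So there are none.

(3) After a generic rotation, $\mathbb L\cap\{q=0\}=\{0\}$, and (2) applies. Scaling contracts $\mathbb L$ to the covector $o=(0,0;dt)$. So $\mu sh_{\mathbb L}(\mathbb L)$ is the stalk of $\mu sh_{\mathbb L}$ at $o$.

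For $F,G\in\mathcal C_{\mathbb L}$, take the stalk of Sato's triangle at the origin. By conicity it reads
$$\operatorname{Hom}(\Gamma_c(F)[n+1],G_0)\to\operatorname{Hom}(F,G)\to\mu hom(F,G)_o .$$
The first term is zero, which proves full faithfulness.

The ray of $o$ is the only direction of $\mathbb L$ over the origin. By the refined cut-off lemma [KS, 5.2.3], a germ at $o$ is therefore represented near the origin by a sheaf $F$ whose nonzero microsupport lies in the cone over $\mathbb L$. This sheaf is constant along scaling orbits, so it extends conically. It is constant on $\{t<-C|q|^2\}$. Hence it differs from $F*\mathbf k_{[0,\infty)}\in\mathcal C_{\mathbb L}$ by a constant sheaf. This proves essential surjectivity.

Finally, restriction to a triangulated closed ball embeds $\mathcal C_{\mathbb L}$ in the representations of a finite poset, and preserves colimits. This gives the compactness statement. ∎

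We now describe $\mathcal C$ in angle coordinates. We regard a point $x\in(\mathbb C^*)^n$ as the covector $p\,d\theta$. For $b\in\mathbb Q^n$ put
$$O_b=b+(0,\tfrac12)^n,\qquad B_b=b+[\tfrac1{16},\tfrac7{16}]^n .$$
Let $\mathcal D_b\subset Sh(O_b)$ be generated under colimits and shifts by the box sheaves $\mathbf k_{[\alpha,\beta)}$, where $\alpha,\beta\in B_b$ and $[\alpha,\beta)=\prod[\alpha_j,\beta_j)$.

**Lemma 3.2.** *There are functors $\Phi_b:\mathcal D_b\to\mathcal C$ and $\Psi_b:\mathcal C\to Sh(O_b)$ with the following properties.*

1. *$\Phi_b$ is fully faithful and commutes with colimits and external products.*
2. *$\operatorname{Hom}(\Phi_bG,F)=\operatorname{Hom}(G,\Psi_bF)$.*
3. *Where all $p_j>0$, the set $ss(\Phi_bG)$ equals $SS(G)$, and $SS(\Psi_bF)$ equals the part of $ss(F)$ over $O_b$.*

*Proof.* Using $\mathsf R_b$, assume $b=0$. Identify $O_0$ with $\mathbb R^n$ by $s_j=-\cot2\pi\theta_j$. Form the sheaf $\mathfrak F(G\boxtimes\mathbf k_{[0,\infty)})$ on $\mathbb R_Q^n\times\mathbb R$. For an interval $[s,s')$ it is the constant sheaf on $\{Q>0,\ sQ\le t<s'Q\}$. So for every $G\in\mathcal D_0$ it is extended by zero from the open orthant. Substitute $Q_j=q_j^2/2$ with $q_j>0$, and extend by zero. This defines $\Phi_0$, and (1) is clear.

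Conversely, restrict $F$ to the open orthant, substitute, extend by zero in $Q$, and apply $\mathfrak F^{-1}$. By conicity, the microsupport of the result in $\{\xi_0>0\}$ lies over $t=0$. Such an object of $\mathcal T$ has the form $G'\boxtimes\mathbf k_{[0,\infty)}$. Put $\Psi_0F=G'$. This gives (2).

The covector $\sum Q_j\,ds_j$ goes to the point with coordinates $x_j=q_j(\cot2\pi\theta_j+i)$. This has argument $2\pi\theta_j$, and $Q_j\,ds_j=\pi|x_j|^2d\theta_j$. Also $ss(\Phi_0G)$ lies in the closed product of sectors over $B_0$, since this holds for boxes. This gives (3). ∎

## 4. Factorizations with rational exponents

### 4.1 Root stacks and generators

Let $\mathcal Y_m$ be the stack obtained by replacing each $a_i$ by $ma_i$. We call its coordinates $z_i^{1/m}$. It has line bundles $\mathcal O(d)$ for $d\in\frac1m\mathbb Z^N$, with maps $z^e:\mathcal O(d)\to\mathcal O(d+e)$ for $e\geq0$.

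Let $\mathcal X_m$ be the corresponding stack for the undivided orthant. It has coordinates $y_j^{1/m}$, in which $w$ is the Fermat polynomial of degree $m$. There is a map $\rho:\mathcal Y_m\to\mathcal X_m$ with $\rho^*\mathcal O(v)=\mathcal O(Av)$.

The map $\rho$, and the maps $\mathcal Y_{m'}\to\mathcal Y_m$ for $m\mid m'$, are proper with derived pushforward of $\mathcal O$ equal to $\mathcal O$. By the projection formula, pullback of factorizations is fully faithful. So we have categories
$$\mathcal P=\bigcup_m\operatorname{mf}(\mathcal X_m,w)\ \subset\ \mathcal B=\bigcup_m\operatorname{mf}(\mathcal Y_m,w).$$

A coherent sheaf $E$ killed by $w$ defines a factorization $[E]$. We extend this to filtered colimits of such sheaves over all levels $m$, with values in $\operatorname{Ind}\mathcal B$. Short exact sequences give exact triangles. For coherent sheaves we usually omit the brackets.

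Let $\tau$ be interior, $d\in\mathbb Q^N$ and $c\in\mathbb Q^\tau$, with $0<d_i-c_i\le1$ for $i\in\tau$. Put
$$E(\tau,c,d)=\mathcal O(d)/(z_i^{d_i-c_i}:i\in\tau).$$
Every $y_j$ kills this sheaf. For $I\subset\tau$, let $d_I$ be $d$ with $d_i$ replaced by $c_i$ for $i\in I$. Call $(\tau,c,d)$ *ample* if every $d_I$ is ample.

For $\bar c\in(\frac1m\mathbb Z/\mathbb Z)^\tau$, let $\mathcal B_m(\tau,\bar c)$ be the thick subcategory generated by the $E(\tau,c,d)$ with $d\in\frac1m\mathbb Z^N$, $d_i-c_i=\frac1m$ and $c\equiv\bar c$. These sheaves are line bundles on
$$Z_\tau=\{z_i^{1/m}=0:i\in\tau\}\subset\mathcal Y_m .$$
The grading splits any coherent sheaf on $Z_\tau$ into summands indexed by $\bar c$, which we call its *types*. By the syzygy theorem, the summand of type $\bar c$ lies in $\mathcal B_m(\tau,\bar c)$.

**Lemma 4.1.**

1. *$E(\tau,c,d)$ lies in the thick subcategory generated by its ample twists $E(\tau,c+e|_\tau,d+e)$, $e\in\mathbb Z^N$.*
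2. *Let $\mathcal S\subset\operatorname{coh}\mathcal Y_m$ be a Serre subcategory stable under twists by $\mathbb Z^N$. Every factorization with terms in $\mathcal S$ is split-generated by sheaves in $\mathcal S$ that are $\mathcal O_{Z_\tau}$-modules for interior cones $\tau$. In particular the $\mathcal B_m(\tau,\bar c)$ split-generate $\operatorname{mf}(\mathcal Y_m,w)$.*

*Proof.* (1) Choose an ample $h\in\mathbb Z^N$ whose vertices $v_\sigma$ are integral. The monomials $z^{h-Av_\sigma}$ have no common zero on $U$. Their Koszul complex resolves $E$ by sums of twists $E(lh+Au)$ with $l\ge1$ and $u\in\mathbb Z^n$. These are ample once $h$ is replaced by a large multiple.

(2) Some torus vector field sends $w$ to $y_j$. So $w$ has no critical point where $y_j\ne0$. Hence $y_j$ acts nilpotently on any factorization $X$, and $X$ is a summand of $X\otimes\operatorname{Kos}(y_1^r,\dots,y_n^r)$ for large $r$.

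This tensor product is an iterated extension of shifts of its Koszul homology factorizations. These have terms in $\mathcal S$ and are supported on $\{y=0\}$, which is the union of the $Z_\tau$ with $\tau$ interior. Filtering by the ideals of the $Z_\tau$ reduces to factorizations on a single $Z_\tau$. There $w=0$. So the kernel of the differential is a subfactorization, and both it and the quotient have zero differential. ∎

### 4.2 Approximation by products

For $X\in\operatorname{Ind}\mathcal B$ put
$$X^-=\operatorname*{colim}_{\delta\downarrow0}X(-\delta A\mathbf 1),\qquad\delta\in\mathbb Q_{>0}.$$

By a *module* we mean a $\mathbb Q^n$-graded module over $\mathbf k[y^{\mathbb Q^n_{\ge0}}]$. Equivalently, it is a presheaf $v\mapsto\operatorname{Hom}(\mathcal O(v),M)$ on the poset $\mathbb Q^n$. Define $M^-$ as above, using twists by $-\delta\mathbf 1$. There is an exact, colimit-preserving functor $M\mapsto M^{sh}$ to sheaves on $\mathbb R^n$. It sends $\mathcal O(v)$ to the constant sheaf on the open set $\{\theta_j<v_j\text{ for all }j\}$.

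A *half-open polyhedron* $\Pi\subset\mathbb R^n$ is defined by finitely many rational conditions $\ell\ge c$ or $\ell<d$, with $\ell\in\mathbb Q^n_{\ge0}\setminus0$. Let $M_\Pi$ be the presheaf equal to $\mathbf k$ on $\Pi$ and to $0$ elsewhere, with identity maps within $\Pi$. Then $M_\Pi^-=M_\Pi$ and $M_\Pi^{sh}=\mathbf k_\Pi$. At each point of $\bar\Pi$, the microsupport $SS(\mathbf k_\Pi)$ lies in the convex cone spanned by the forms $\ell$ of the walls through that point [KS, 5.4.14].

For ample $(\tau,c,d)$ put
$$\Pi(\tau,c,d)=\{\theta:\ a_k(\theta)<d_k\text{ for all }k,\ \ a_i(\theta)\ge c_i\text{ for }i\in\tau\}.$$
Because $\tau$ is interior, this set is bounded and every $y_j$ kills its module. By ampleness, the indices of the walls through any point of its closure form, together with $\tau$, a cone of $\Sigma$.

Let $E$ be a $\mathbb Q^N$-graded sheaf, $\sigma\in\Sigma$ and $e\in\mathbb Q^\sigma$. Write $E_{\sigma,e}$ for the space of homogeneous maps $\mathcal O(e)\to E$ over the chart $\{z_k\ne0:k\notin\sigma\}$.

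**Lemma 4.2.**

1. *$(L\rho^*M^-)_{\sigma,e}\cong\Gamma_c(\{a_i>e_i,\ i\in\sigma\},M^{sh})[n]$, naturally in $M$.*
2. *For ample $(\tau,c,d)$ we have $E(\tau,c,d)^-\cong[M_{\Pi(\tau,c,d)}]$.*
3. *$X\mapsto X^-$ is a fully faithful functor $\mathcal B\to\operatorname{Ind}\mathcal P$.*

*Proof.* (1) Both sides preserve colimits. For $M=\mathcal O(v)$, both equal $\mathbf k$ if $a_i(v)>e_i$ for all $i\in\sigma$, and vanish otherwise. These identifications are compatible with the maps $\mathcal O(v)\to\mathcal O(v')$.

(2) Let $d$ be ample and let $P_d=\{a_k<d_k\text{ for all }k\}$. The open convex set $P_d\cap\{a_i>e_i,\ i\in\sigma\}$ is nonempty exactly when $e_i<d_i$ for all $i\in\sigma$. By (1), the natural map $L\rho^*M_{P_d}\to\mathcal O(d)^-$ is an isomorphism.

The cube of modules $M_{P_{d_I}}$ resolves $M_\Pi$, and the cube of line bundles $\mathcal O(d_I)$ resolves $E$. Hence $L\rho^*M_\Pi=E^-$.

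Now $w$ is a nonzerodivisor on both stacks. So for any module $M$ killed by the $y_j$, the object $\rho^*[M]$ has a natural finite filtration with quotients $[L_k\rho^*M][k]$. This proves (2).

(3) The image lies in $\operatorname{Ind}\mathcal P$ by (2) and Lemma 4.1. Suppose $X,X'$ come from level $m$, and $0\le e_i<1/m$ for all $i$. Then $\mathcal O(e)$ pushes forward to $\mathcal O$ on $\mathcal Y_m$, so $\operatorname{Hom}(X,X'(e))=\operatorname{Hom}(X,X')$. Therefore
$$\operatorname{Hom}(X^-,X'^-)=\lim_\delta\operatorname*{colim}_{\delta'}\operatorname{Hom}\big(X,X'((\delta-\delta')A\mathbf 1)\big)=\operatorname{Hom}(X,X').\qquad∎$$

## 5. The mirror functor

### 5.1 Construction

Let $\mathcal P_1$ denote $\mathcal P$ for $n=1$. It is the union of the derived categories of the quivers $A_{m-1}$. For $0<\beta-\alpha<1$, let $P_{\alpha\beta}=\operatorname{coker}(\mathcal O(\alpha)\to\mathcal O(\beta))$, so that $P_{\alpha\beta}^{sh}=\mathbf k_{[\alpha,\beta)}$. We use the following standard facts.

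* $P_{\alpha\beta}[1]\cong P_{\beta,\alpha+1}$.
* For fixed $\alpha$, the $P_{\alpha v}$ generate. The complex $\operatorname{Hom}(P_{\alpha v},P_{\alpha v'})$ is $\mathbf k$, spanned by the inclusion, if $v\le v'$. It is $0$ otherwise.
* Two such objects are orthogonal if their closed arcs in $\mathbb R/\mathbb Z$ are disjoint.
* The external product is an equivalence $\mathcal P_1^{\otimes n}\simeq\mathcal P$ [BFK, Corollary 2.40].

Put $s(v)=-\cot2\pi v$. For rational $v\in(0,1)$ define conic sheaves on $\mathbb R_q\times\mathbb R_t$ by
$$G_v=\begin{cases}\mathbf k_{\{q\ge0,\ t\ge s(v)q^2/2\}}&v<\frac12,\\ \mathbf k_{\{q=0,\ t\ge0\}}&v=\frac12,\\ \mathbf k_{\{q<0,\ t\ge s(v)q^2/2\}}[1]&v>\frac12.\end{cases}$$

For $I,I'\subset\mathbb R$ among the sets occurring here,
$$\operatorname{Hom}\big(\mathbf k_{\{q\in I,\,t\ge sq^2/2\}},\mathbf k_{\{q\in I',\,t\ge s'q^2/2\}}\big)=\operatorname{Hom}\big(\mathbf k_{I\cap\{sq^2\le s'q^2\}},\mathbf k_{I'}\big).$$
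To see this, shear so that $s'=0$. Then replace $\mathbf k_{\{t\ge0\}}$ by $\mathbf k_{\{t=0\}}$ in the target. This is allowed because $\mathcal T$ is left orthogonal to sheaves with $\xi_0\le0$.

So $\operatorname{Hom}(G_v,G_{v'})$ is $\mathbf k$ for $v\le v'$ and $0$ otherwise. The generators are restriction maps and connecting maps, and their compositions are nonzero. Hence $P_{0v}\mapsto G_v$ extends to a fully faithful exact functor $\Phi^{(1)}$ on $\mathcal P_1$.

For $v<v'$ the cone of $G_v\to G_{v'}$ is, up to shift, the constant sheaf on one of three kinds of region: a half-open cusp, the region above a $C^1$ piecewise parabola, or the region above a half parabola. In each case its $ss$ consists of the rays of angles $2\pi v$ and $2\pi v'$. Thus, for all $\alpha,\beta$, the set $ss\,\Phi^{(1)}(P_{\alpha\beta})$ is the union of the rays of angles $2\pi\alpha$ and $2\pi\beta$.

Take the $n$-fold external product of $\Phi^{(1)}$ and extend by colimits. This gives a functor $\Phi:\operatorname{Ind}\mathcal P\to\mathcal C$. The **mirror functor** is
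$$\kappa(X)=\Phi(X^-),\qquad X\in\operatorname{Ind}\mathcal B.$$

Let $\mathcal M_b$ be the subcategory of the derived category of modules generated, under colimits and shifts, by the box modules $\boxtimes_jP_{\alpha_j\beta_j}$ with $\alpha,\beta\in B_b$. It contains $M_\Pi$ whenever $\bar\Pi\subset\operatorname{int}B_b$. By the facts above, $[\,\cdot\,]$ embeds it fully faithfully in $\operatorname{Ind}\mathcal P$.

**Lemma 5.1.** *On $\mathcal M_b$ there is a natural isomorphism $\Phi[M]\cong\Phi_b(M^{sh})$, up to a shift depending only on $b$. If $M'\in\mathcal M_{b'}$ and $b'-b\in\frac12\mathbb Z^n\setminus\mathbb Z^n$, then $\Psi_b\Phi[M']=0$.*

*Proof.* By external products and colimits, it suffices to treat intervals with $n=1$. Let $\alpha$ be the left endpoint of $B_b$, and let $v\in B_b$ with $v>\alpha$.

The object $\mathsf R_b^{-1}\Phi(P_{\alpha v})$ has $ss$ equal to two rays in $\{q>0\}$. By Lemma 3.1(2), it vanishes outside the cusp between the two corresponding half parabolas, and it is constant on the half-open cusp. Its endomorphism complex is $\mathbf k$, so it has rank one. Thus $\Phi(P_{\alpha v})$ is a shift of $\Phi_b(\mathbf k_{[\alpha,v)})$.

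Both functors are fully faithful on these objects, so the shift does not depend on $v$. The Hom spaces between these objects are at most one-dimensional and lie in degree $0$. So the isomorphisms become natural once we rescale them to commute with the maps to the last $P_{\alpha v}$. These objects generate, which proves the first claim.

For an interval in $B_{b+1/2}$, the same argument gives a cusp in $\{q<0\}$. The functor $\Psi_b$ kills it. ∎

**Proposition 5.2.** *The functor $\kappa:\mathcal B\to\mathcal C$ is fully faithful. It sends $\operatorname{mf}(\mathcal Y_m,w)$ to compact objects of $\mathcal C_{\mathbb L_m}$.*

*Proof.* Call a half-open polyhedron *small* if its sup-diameter is less than $\frac1{16}$. Cutting along a rational grid writes $[M_{\Pi(\tau,c,d)}]$ as an iterated extension of objects $[M_\Pi]$ with $\Pi$ small. By Lemmas 4.1 and 4.2, it suffices to check that $\Phi$ is fully faithful on a pair $[M_\Pi],[M_{\Pi'}]$ with $\Pi,\Pi'$ small.

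Choose $b$ and $b'\in b+\frac12\mathbb Z^n$ such that $\bar\Pi\subset\operatorname{int}B_b$ and $\bar\Pi'\subset\operatorname{int}B_{b'}$. This is possible because two arcs of length less than $\frac1{16}$ in $\mathbb R/\frac12\mathbb Z$ leave a gap longer than $\frac18$.

If $b'-b\notin\mathbb Z^n$, both Hom complexes vanish, by orthogonality of disjoint arcs and by Lemma 5.1. Otherwise we may take $b'=b$, since integer translations are shifts. By Lemmas 3.2 and 5.1, it then remains to show that
$$\operatorname{Hom}(M_\Pi,M_{\Pi'})=\operatorname{Hom}(\mathbf k_\Pi,\mathbf k_{\Pi'}).$$

The right adjoint of $sh$ sends a sheaf $G$ to $v\mapsto\Gamma(\{\theta_j<v_j\},G)$. By [KS, 3.5.3], the cone $C$ of the unit on $M_{\Pi'}$ satisfies $C^-=0$. Since $M_\Pi=M_\Pi^-$, we have
$$\operatorname{Hom}(M_\Pi,C)=\lim_{\delta\downarrow0}\operatorname{Hom}(M_\Pi,C(\delta\mathbf 1)).$$
The transition maps factor through twists of $C^-$, so this limit vanishes. Full faithfulness follows.

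Now let $E=E(\tau,c,d)$ be an ample generator of level $m$, with polytope $\Pi$. Given $x\in(\mathbb C^*)^n$, choose a $\mathbb Z^n$-periodic grid whose walls miss $\theta(x)$. By Lemmas 3.2 and 5.1, $x\in ss(\kappa E)$ only if $x$ lifts to $SS(\mathbf k_\Pi)$. The walls through a point of $\bar\Pi$ span a cone of $\Sigma$, and they lie at levels in $\frac1m\mathbb Z$. So $x\in\mathbb L_m$. By Lemma 3.1(1), $ss(\kappa E)\subset\mathbb L_m$.

Each of the finitely many pieces of $\kappa E$ is semialgebraically constructible with perfect stalks. So $\kappa E$ is compact. ∎

### 5.2 Detecting microsupport

The next two results show that the generators detect prescribed parts of the microsupport.

**Lemma 5.3.** *Let $F\in\mathcal C$ and $\epsilon>0$. Suppose no point of $ss(F)$ satisfies both $p\in\operatorname{St}(\tau)$ and $a_i(\theta)\in(c_i-\epsilon,d_i)+\mathbb Z$ for all $i\in\tau$. Then $\operatorname{Hom}(\kappa E(\tau,c,d),F)=0$.*

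*Proof.* By Lemma 4.1(1), assume $(\tau,c,d)$ is ample, with polytope $\Pi$. We tilt the walls of $\Pi$ so that their conormals lie in $\operatorname{St}(\tau)$.

Let $\ell=\sum_{i\in\tau}a_i$, and choose an integer $C$ with $\ell+C>0$ on $\bar\Pi$. For small rational $\delta>0$ put
$$\Pi_\delta=\{\theta:\ \theta+\delta(\ell(\theta)+C)\mathbf 1\in\Pi\}.$$
The structure maps of the presheaf $M_\Pi$ give $M_\Pi=\operatorname{colim}_{\delta\downarrow0}M_{\Pi_\delta}$. The $y_j$ kill all these modules. So it suffices to show that $\operatorname{Hom}(\Phi[M_{\Pi_\delta}],F)=0$.

On $\bar\Pi_\delta$ we have $c_i-\epsilon<a_i<d_i$ for $i\in\tau$. The walls of $\Pi_\delta$ have forms $a_k+\delta a_k(\mathbf 1)\ell$. At each point, the forms of the walls through it span, together with $\ell$, a closed cone in $\operatorname{St}(\tau)\cup\{0\}$.

Cut $\Pi_\delta$ into small half-open pieces $\Pi'$, using $n$ independent forms very close to $\ell$. Since $\operatorname{St}(\tau)$ is open, each piece has the same property.

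For a piece in $B_b$, let $G=\mathcal Hom(\mathbf k_{\Pi'},\Psi_bF)$. By hypothesis, $SS(\Psi_bF)$ misses $\bar\Pi'\times\operatorname{St}(\tau)$. So [KS, 5.4.14] applies and gives
$$SS(G)\subset SS(\Psi_bF)-SS(\mathbf k_{\Pi'}).$$
This set contains $\ell$ at no point. The sheaf $G$ has compact support, so the microlocal Morse lemma [KS, 5.4.19] gives $\Gamma(G)=0$. Thus $\operatorname{Hom}(\Phi[M_{\Pi'}],F)=0$. ∎

**Proposition 5.4.** *Let $F\in\mathcal C_{\mathbb L_m}$, let $\tau$ be interior, and let $\bar c\in(\frac1m\mathbb Z/\mathbb Z)^\tau$. The following are equivalent.*

1. *$\operatorname{Hom}(\kappa X,F)=0$ for all $X\in\mathcal B_m(\tau,\bar c)$.*
2. *No point of $ss(F)$ satisfies both $p\in\operatorname{St}(\tau)$ and $(a_i(\theta))_{i\in\tau}\equiv\bar c$.*

*Proof.* On $\mathbb L_m$, the condition $p\in\operatorname{St}(\tau)$ forces $a_i(\theta)\in\frac1m\mathbb Z$ for $i\in\tau$. So Lemma 5.3 gives (2)⇒(1).

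Assume (1). Fix $p^0\in\operatorname{St}(\tau)$ and $\theta^0\in\mathbb R^n$ such that $c=(a_i(\theta^0))_{i\in\tau}$ represents $\bar c$. Let $\mathcal N\subset\operatorname{Ind}\mathcal B$ consist of the $X$ with $\operatorname{Hom}(\kappa X,F)=0$. It is closed under colimits and extensions.

*Step 1: if $m\mid m'$ and $|c'-c|_\infty<\frac1m$, then $\mathcal B_{m'}(\tau,\bar c')\subset\mathcal N$.*

By Lemma 5.3, $\mathcal N$ contains every $E(\tau',c'',d'')$ for which some interval $[c''_i,d''_i)$ misses $\frac1m\mathbb Z$. This settles the case $c'\ne c$.

If $c'=c$, take a generator and round the entries of $d$ up to $\frac1m\mathbb Z$, one at a time. Each step is an inclusion whose cokernel is zero or of the kind just described. The last term lies in $\mathcal B_m(\tau,\bar c)$.

*Step 2: suitable parallelepipeds near $\theta^0$ lie in $\mathcal N$.*

Choose independent rational forms $\ell_1,\dots,\ell_n$ that span a cone in $\operatorname{St}(\tau)\cup\{0\}$ with $p^0$ in its interior. Let $\Pi=\{\alpha_j\le\ell_j<\beta_j\}$ be small, with $|a_i-c_i|<\frac1{2m}$ on $\bar\Pi$ for $i\in\tau$. By Lemma 4.2(1),
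$$(L\rho^*M_\Pi)_{\sigma,e}=\Gamma_c(\Pi\cap\{a_i>e_i,\ i\in\sigma\},\mathbf k)[n].$$

Let $\sigma'\subset\sigma$ index the hyperplanes $a_i=e_i$ that meet $\bar\Pi$. Suppose $\tau\not\subset\sigma'$. Then the cone $\sigma'$ misses $\operatorname{St}(\tau)$. So there is a vector $v$ with all $\ell_j(v)>0$ and with $a_i(v)<0$ for $i\in\sigma'$. Every line in direction $v$ meets the displayed set in a half-open interval or not at all. Hence the cohomology vanishes.

So the cohomology sheaves of $L\rho^*M_\Pi$ have nonzero components only where $\sigma\supset\tau$ and $|e_i-c_i|<\frac1{2m}$ for $i\in\tau$. They are therefore filtered colimits of coherent sheaves supported on $Z_\tau$, each filtered by $\mathcal O_{Z_\tau}$-modules of the types covered by Step 1. Hence $[M_\Pi]\in\mathcal N$. Since $M_\Pi^-=M_\Pi$, this says that
$$\operatorname{Hom}(\mathbf k_\Pi,\Psi_bF)=0$$
for a chart $B_b$ containing $\bar\Pi$ in its interior.

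*Step 3: conclusion.*

Choose such a $\Pi$ with $\theta^0$ in its interior, and put $G=\mathcal Hom(\mathbf k_\Pi,\Psi_bF)$. Then $G$ agrees with $\Psi_bF$ near $\theta^0$. By Step 2, it has no cohomology on any rational set $\{\ell_j<e_j\text{ for all }j\}$. By [KS, 5.1.1], $(\theta^0,p^0)\notin SS(\Psi_bF)$. This proves (2). ∎

**Theorem 5.5.** *The functor $\kappa$ is an equivalence from $\operatorname{mf}(\mathcal Y_m,w)$ to the compact objects of $\mathcal C_{\mathbb L_m}$, and these objects generate.*

*Proof.* By Proposition 5.2, it suffices to show that any $F\in\mathcal C_{\mathbb L_m}$ right orthogonal to the image is zero. The stars of the interior cones cover $\mathbb R^n_{>0}$. So Proposition 5.4 shows that $ss(F)$ misses $(\mathbb C^*)^n$. By Lemma 3.1(1), $F=0$. ∎

**Proof of Theorem A.** By Theorem 2.1 and (F1), $\mathcal F(f)\simeq\mathcal W(\mathbb C^n,\partial_\infty\mathbb L_1)$. Now apply (F3), Lemma 3.1(3), and Theorem 5.5 with $m=1$. ∎

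## 6. Proof of Theorem B

The opposite page is isotopic to a small pushoff of $F_f$, through pages disjoint from $F_f$. By (F1) and (F2), $\mathcal W(F_f)$ is the kernel of the functor that removes $F_f$ from the stop formed by the two pages. By Theorem 2.1 and (F3),
$$\mathcal W(F_f)\simeq\ker\big(\mathcal C^c_{\mathbb L_+\cup\mathbb L_-}\to\mathcal C^c_{\mathbb L_-}\big).\tag{9}$$
Here $c$ denotes compact objects, and the arrow is left adjoint to the inclusion. We compute both categories as quotients of $\mathcal C^c_{\mathbb L_2}=\operatorname{mf}(\mathcal Y_2,w)$.

Let $\Xi\subset(\frac12\mathbb Z/\mathbb Z)^N$ be a subgroup. The monomials with exponents in $\Xi$ modulo $\mathbb Z^N$ span a graded subring of $\mathbf k[z_i^{1/2}]$. This subring defines a stack $\mathcal Y_\Xi$ and a map $\varpi:\mathcal Y_2\to\mathcal Y_\Xi$. On coherent sheaves, $\varpi_*$ is exact and $\varpi_*\varpi^*=\mathrm{id}$.

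**Lemma 6.1.** *Up to summands, $\varpi_*$ exhibits $\operatorname{mf}(\mathcal Y_\Xi,w)$ as the quotient of $\operatorname{mf}(\mathcal Y_2,w)$ by the categories $\mathcal B_2(\tau,\bar c)$ with $\bar c+\frac12\mathbf 1\notin\Xi|_\tau$.*

*Proof.* Modulo sheaves in $\ker\varpi_*$, the underived functor $\varpi^*$ is exact, and $\varpi^*\varpi_*\to\mathrm{id}$ is an isomorphism. So $\varpi^*$ induces an inverse to $\varpi_*$ once we divide by factorizations with terms in $\ker\varpi_*$.

By Lemma 4.1(2), these factorizations are generated by $\mathcal O_{Z_\tau}$-modules $E\in\ker\varpi_*$ of a single type $\bar c$. If $\bar c+\frac12\mathbf 1\notin\Xi|_\tau$, every module of this type lies in $\ker\varpi_*$. Otherwise $\varpi_*$ is faithful on modules of this type over the open orbit of $Z_\tau$. Then $E$ is supported on smaller strata, and we conclude by descending induction on $\tau$. ∎

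By Proposition 5.4 and Lemma 3.1(1), the right orthogonal of these categories in $\mathcal C_{\mathbb L_2}$ is $\mathcal C_{\mathbb L_{\Xi+\mathbf 1/2}}$. Take $\Xi=\{0,\frac12\mathbf 1\}$ and then $\Xi=\{0\}$. The arrow in (9) becomes the pushforward
$$\operatorname{mf}(\mathcal Z,w)\to\operatorname{mf}(\mathcal Y,w),$$
where $\mathcal Z$ is the root stack $\{\zeta^2=z_1\cdots z_N\}$.

A sheaf on $\mathcal Z$ has an even and an odd part, and pushforward takes the even part. If the even part vanishes, then $\zeta$ acts by zero, and the odd part is an arbitrary coherent sheaf on $\partial\mathcal Y$. This defines a functor
$$\iota:\operatorname{mf}(\partial\mathcal Y,w)\to\operatorname{mf}(\mathcal Z,w).$$
Its image generates the kernel, by the first paragraph of the proof of Lemma 6.1.

The left adjoint of $\iota$ is the odd part of derived restriction to the Cartier divisor $\{\zeta=0\}$. For an object $\iota X$, the term $\operatorname{Tor}_0$ is $X$ and is odd, while $\operatorname{Tor}_1$ is even. So the counit is an isomorphism, and $\iota$ is fully faithful. Therefore the kernel in (9) is $\operatorname{mf}(\partial\mathcal Y,w)$. ∎

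## 7. Proof of Corollary C

Let $W$ be invertible. Number its exponents $a_1,\dots,a_n$ so that $x^{a_i}$ is $x_i^{n_i}$ or $x_i^{n_i}x_{s(i)}$, where $s$ is injective. The polynomial $W$ is weighted homogeneous of degree $1$, with weights $\omega_j>0$.

Choose $K>\max_j(2n_j,1/\omega_j)$ and put
$$f=W+\sum_jc_jx_j^K.$$
For generic $c_j$ this is convenient and nondegenerate, since the coefficients of $W$ can be normalized by rescaling the variables.

**The open books agree.** By Euler's identity, $x_j\partial_jW=\lambda p_j$ implies $W=\lambda\sum\omega_jp_j$, and $\lambda\neq0$ away from the origin. So $(M,W)$ is admissible for every toric sphere $M$. Moreover $t^{-1}f(t^\omega x)\to W(x)$ as $t\to0$, and admissibility is an open condition. Together with Lemma 2.2, this shows that $F_f$ and $F_W$ are deformation equivalent in the sphere. The completion of $F_W$ is $W^{-1}(1)$, by weighted scaling.

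**The mirrors agree.** The simplex $\sigma_0=\{a_1,\dots,a_n\}$ is a facet of the Newton polyhedron of $f$. Choose a regular triangulation whose vertices are exponents of $f$. The chart of $\mathcal Y$ belonging to $\sigma_0$ is the stack $[\mathbb A^n/\Gamma]$ of (BH), and $w$ restricts to $W^T$ there.

We claim that every critical point $z$ of $w$ has $\tau=\{i:z_i=0\}$ equal to $\sigma_0$. The cone $\tau$ is interior, since all $y_j$ vanish at critical points. Say it consists of the exponents $a_i$ for $i\in I$ and the exponents of $x_j^K$ for $j\in J$.

Suppose some $j\notin I\cup J$. Since $\tau$ is interior, $j=s(i)$ for a unique $i\in I$. Near $z$, the monomial $y_j$ is $z_i$ times a unit. The only other monomial of $w$ involving $z_i$ is $y_i$, which is divisible by $z_i^2$. Thus $\partial w/\partial z_i\ne0$ at $z$, a contradiction.

Hence $I\cup J=\{1,\dots,n\}$. Choose $v\in\mathbb R^n_{>0}$ whose pairing with the exponents of $f$ is at least $1$, with equality on $\tau$. Then $v_i\le\frac12$ for all $i$, and $v_j=1/K$ for $j\in J$. Any $j\in J$ would give
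$$a_j(v)\le n_j/K+\tfrac12<1,$$
which is impossible. So $J=\emptyset$ and $\tau=\sigma_0$.

Restriction to an open substack containing the critical locus is an equivalence on factorizations [Or]. So Theorem A gives (BH).

**Milnor fibres.** Conjecture (LU) is immediate for $n=1$ and is proved in [Ha] for $n=2$. Let $n\ge3$. Then no ray of $\Sigma$ is interior, so $w$ is flat on $\partial\mathcal Y$. Under this hypothesis, derived Knörrer periodicity [Hi] gives
$$\operatorname{mf}(\partial\mathcal Y,w)\simeq\operatorname{mf}([U\times\mathbb A^1/\Gamma],\ w+z_0z_1\cdots z_N).$$

Consider a critical point of $w+z_0z_1\cdots z_N$ with $\tau\ne\emptyset$. Differentiating along its torus orbit shows that $\tau$ is interior. Hence $|\tau|\ge2$, and the point is also critical for $w$. So $\tau=\sigma_0$.

All critical points therefore lie over the chart of $\sigma_0$. On that chart the potential is $W^T+z_0z_1\cdots z_n$. So Theorem B gives (LU). ∎
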